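\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}\newcommand{\TT}{\mathbb T}
\newcommand{\Cs}{\mathrm C^*}\newcommand{\Csr}{\mathrm C^*_{\mathrm{red}}}
\newcommand{\rC}{\mathrm C}\newcommand{\rK}{\mathrm K}\newcommand{\rH}{\mathrm H}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}
\newcommand{\fq}{\mathfrak q}\newcommand{\fp}{\mathfrak p}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}\newcommand{\cG}{\mathcal G}\newcommand{\cM}{\mathcal M}
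\newcommand{\Hom}{\operatorname{Hom}}\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\vphi}{\varphi}\newcommand{\veps}{\varepsilon}

\title{Classification of the group C*-algebras\\ of rational filiform groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a torsion-free divisible nilpotent group of finite rank and maximal class. We determine all discrete groups whose reduced C*-algebra is isomorphic with that of $G$. The complete invariant is the tower of Gysin sequences along the upper central series. As a consequence, infinitely many unipotent groups over $\QQ$, pairwise non-isomorphic even over $\CC$, share one group C*-algebra, and this algebra does not determine the derived length. The proof assembles isomorphisms of simple quotients by a continuous selection over the solenoid.
\end{abstract}

\section{Introduction}

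A discrete group is C*-superrigid if no other group has the same reduced C*-algebra. Torsion-free abelian groups have this property \cite{Sche}, and Ioana, Popa and Vaes \cite{IPV} asked about torsion-free groups in general. Eckhardt and Raum \cite{ER} proved it for torsion-free finitely generated 2-step nilpotent groups, and Omland \cite{Om} for free nilpotent groups. Curda, Hua and Slutsky \cite{CHS} recently showed that it fails for free products of infinite groups. Thus the underlying problem is to say exactly which information on $G$ is stored in $\Csr(G)$.

For nilpotent groups, Eckhardt and Raum proposed two directions: dropping finite generation and allowing higher class. They identified three obstacles. One has to recognise the centre, to understand K-theory and traces of twisted group algebras, and to find a substitute for the cup product, from which they read off the extension cocycle. We follow both directions at once and solve the isomorphism problem for a family of groups of unbounded nilpotency class. It turns out that there is no such substitute. The C*-algebra knows the extension class only as a linear operator on homology, and this does not determine the group.

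A \emph{rational group} is a group $G=\exp\fg$, where $\fg$ is a finite dimensional nilpotent Lie algebra over $\QQ$. These are the torsion-free divisible nilpotent groups of finite rank, or equivalently the groups of rational points of unipotent algebraic groups. If $\fg$ has class $c$, then dividing repeatedly by the centre gives a tower
\[
 \fg=\fg_c\to\fg_{c-1}\to\dots\to\fg_1
\]
with $\fg_1$ abelian. We call $G$ \emph{serial} if all these maps have one-dimensional kernel. The main examples are the filiform groups, that is, those of maximal class, which occur in families with arbitrarily many parameters. After choosing a generator of the kernel, each step of the tower has an exact Gysin sequence in rational homology
\[
 \rH_*(\fg_{i+1})\xrightarrow{\pi}\rH_*(\fg_i)\xrightarrow{\sigma}\rH_{*-2}(\fg_i)\xrightarrow{\iota}\rH_{*-1}(\fg_{i+1}),
\]
where $\sigma$ is the cap product with the extension class. A linear map between homology spaces is \emph{pointed} if it preserves the parity of degrees, is the identity on $\rH_0=\QQ$ and preserves $\rH_+=\bigoplus_{k>0}\rH_k$. Two serial groups $\exp\fg$ and $\exp\fh$ of the same class are \emph{Gysin equivalent} if, for some choice of the generators, there are pointed linear isomorphisms $F_i\colon\rH_*(\fg_i)\to\rH_*(\fh_i)$ that commute with all maps $\pi,\sigma,\iota$, with $F_1$ the exterior power of an isomorphism $\fg_1\to\fh_1$.

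\begin{introtheorem}\label{A}
Let $G$ be a serial rational group and $H$ any discrete group. Then $\Csr(H)\cong\Csr(G)$ if and only if $H$ is a serial rational group that is Gysin equivalent to $G$.
\end{introtheorem}

So the isomorphism problem becomes a finite system of polynomial equations over $\QQ$. It has solutions that do not come from Lie algebra isomorphisms over any field.

\begin{introtheorem}\label{B}
There are filiform Lie algebras $\fg_{s,t}$, $s,t\in\QQ$, of dimension $8$ over $\QQ$ such that
\begin{itemize}
\item the C*-algebras $\Csr(\exp\fg_{s,t})$ are all isomorphic,
\item the complex Lie algebras $\fg_{s,0}\otimes\CC$, $s\geq0$, are pairwise non-isomorphic, and
\item the group $\exp\fg_{s,t}$ is metabelian if and only if $t=0$.
\end{itemize}
\end{introtheorem}

The C*-algebra of a torsion-free nilpotent group therefore does not determine its Malcev completion, not even up to finitely many possibilities after extension of scalars. This is an effect of the norm completion: the division ring of fractions of $\QQ G$ does determine a torsion-free nilpotent group $G$ \cite{LW}.

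Both results rest on a lifting theorem. In its statement we identify $\rK_*(\Csr G)\otimes\QQ$ with $\rH_*(\fg)$.

\begin{introtheorem}\label{C}
Let $G=\exp\fg$ and $H=\exp\fh$ be non-abelian rational groups, each with centre $Z=\QQ$. Let $\vphi_0\colon\Csr(G/Z)\to\Csr(H/Z)$ be an isomorphism that preserves the canonical traces and induces a map $F_0$ with $F_0\sigma=\sigma F_0$. Then $\vphi_0$ lifts to a trace preserving isomorphism $\vphi\colon\Csr(G)\to\Csr(H)$. The map induced by $\vphi$ can be chosen to be any pointed isomorphism $F\colon\rH_*(\fg)\to\rH_*(\fh)$ with $\pi F=F_0\pi$ and $F\iota=\iota F_0$.
\end{introtheorem}

The last assertion is the source of flexibility. Already for $\vphi_0=\mathrm{id}$ it produces automorphisms that act on homology as no group automorphism does. They can be used to move the extension class of the next step.

To prove Theorem \ref{C}, we view both algebras as bundles over the solenoid $\hat\QQ$. All fibres but one are simple, and the Elliott classification matches them one at a time. The problem is to do so continuously and with limit $\vphi_0$ at the exceptional fibre. Michael's selection theorem does not apply directly, because $\rK_1$ is divisible while $\rK_0$ need not be, which obstructs local connectedness. We therefore attach K-theoretic homotopies to the fibre isomorphisms and select among those for which a real and a profinite defect vanish.

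The local analysis uses Schafhauser's method \cite{Scha} in the form given in \cite{CGSTW}. The defect adapts the rotation maps and Ext classes of Kishimoto--Kumjian \cite{KK} and Lin \cite{Lin}. The use of a homotopy lemma for almost commuting unitaries follows \cite{BEEK}. One-parameter fields of purely infinite algebras were classified by Dadarlat and Elliott \cite{DE}.

Our method does not decide whether finitely generated nilpotent groups with isomorphic C*-algebras are commensurable. For them the non-simple fibres are dense. In particular, we make no claim about lattices in the groups of Theorem \ref{B}.

Section \ref{sec:prelim} collects the tools we need. Section \ref{sec:K} computes the K-theory of the bundle over the solenoid. Theorems \ref{C}, \ref{B} and \ref{A} are proved in Sections \ref{sec:lift}, \ref{sec:examples} and \ref{sec:class}, respectively.

\section{Preliminaries}\label{sec:prelim}

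For amenable $G$ we write $\Cs(G)$ for $\Csr(G)$. Traces are denoted by $\tau$, and $\cZ$ is the Jiang--Su algebra.

\subsection{K-theory of rational groups}

A \emph{lattice} in $G=\exp\fg$ is a finitely generated subgroup of full rank. The group $G$ is the directed union of its lattices, and its reduced integral homology is the vector space $\rH_+(\fg)$ \cite{No,HMR}. Hence the assembly map, which is bijective by \cite{HK}, and the Chern character identify
\begin{equation}\label{eq:K}
 \rK_*(\Cs G)=\ZZ\cdot1\oplus\rH_+(\fg).
\end{equation}
By the $\mathrm L^2$-index theorem the canonical trace induces the projection $\veps\colon\rH_*(\fg)\to\rH_0(\fg)=\QQ$. Since $\rH_+(\fg)$ is the largest divisible subgroup of \eqref{eq:K}, every isomorphism between C*-algebras of rational groups induces a pointed map.

\subsection{The bundle over the solenoid}\label{sec:bundle}

Let $X=\hat\QQ$, with trivial character $0$. This space is compact, connected and one-dimensional. Locally it is a \emph{box}, that is, the product of an interval and a Cantor set. It has arbitrarily fine finite covers by closed boxes that meet only along their ends. The characters $\chi_\theta(a)=e^{2\pi i\theta a}$, $\theta\in\RR$, form the path component of $0$, which is dense. Restriction to $\ZZ$ is a map $X\to\RR/\ZZ$ that factors through every connected finite cover. We have $\rH^1(X;\ZZ)=\QQ$ and $\rH^1(X;\ZZ/N)=0$.

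Let $G$ be a non-abelian rational group with centre $Z=\QQ$ and put $A=\Cs(G)$. The centre of $A$ is $\rC(X)$, and $A$ is a continuous bundle over $X$ \cite[Sections 2 and 3]{ER}. The fibre $A_\chi$ is a twisted group algebra of $G/Z$. Its canonical trace is faithful and depends continuously on $\chi$. Each fibre is an inductive limit of iterated crossed products by $\ZZ$, so it is nuclear and satisfies the UCT.

\begin{lemma}\label{lem:fibres}
For $\chi\neq0$ the algebra $A_\chi$ is simple and $\cZ$-stable, and has a unique trace, stable rank one, real rank zero and strict comparison.
\end{lemma}

\begin{proof}
A finite conjugacy class of $G/Z$ consists of one central element. If $y\notin Z$ is central modulo $Z$, then $[y,G]=Z$, on which $\chi$ is non-trivial. So Kleppner's condition holds, and $A_\chi$ is simple with a unique trace \cite{BO}.

The bound of \cite{EM} on the nuclear dimension of the algebra of a lattice depends only on its rank. Hence $A_\chi$ has finite nuclear dimension and is $\cZ$-stable \cite{Wi}. The rotation algebras generated by $y$ and one more group element show that $\tau(\rK_0(A_\chi))$ contains all $r$ with $e^{2\pi ir}\in\chi(\QQ)$. This set is dense, and the remaining claims follow from \cite{Ro}.
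\end{proof}

By the classification theorem (see \cite{CGSTW}), an isomorphism between the K-groups of two such fibres that preserves the unit and the trace is induced by an isomorphism of C*-algebras.

\subsection{Embeddings into ultraproducts}

Let $D_n$ be separable unital C*-algebras with torsion-free K-theory and the properties listed in Lemma \ref{lem:fibres}. Let $E=\prod_\omega D_n$ for a free ultrafilter $\omega$, with limit trace $\tau$, and let $J=\{x\in E\mid\tau(x^*x)=0\}$. Then $E/J$ is a $\mathrm{II}_1$ factor.

The map $\rK_*(E)\to\prod_\omega\rK_*(D_n)$ is injective, by cancellation and the bound on exponential length in real rank zero \cite{Lin93}. By stable rank one and comparison, its image consists of all sequences in degree $1$ and of the sequences of bounded trace in degree $0$. In particular $\tau(\rK_0(E))=\RR$, and the six-term sequence gives
\begin{equation}\label{eq:KJ}
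 \rK_0(J)=\ker(\tau\colon\rK_0(E)\to\RR),\qquad\rK_1(J)=\rK_1(E).
\end{equation}

Every separable subalgebra of $E$ commutes with a unital copy of $\cZ$, so $E$ is separably $\cZ$-stable. The ideal $J$ has real rank zero, and each of its projections is equivalent to an orthogonal one. So $J$ is separably stable \cite{HR,Scha}. Therefore the classification of lifts \cite[Section 8]{CGSTW} applies. It says the following for a separable unital nuclear $C$ and a unital $\psi\colon C\to E$ that is injective modulo $J$.
\begin{itemize}
\item Every $\lambda\in\mathrm{KL}(C,J)$ with $\lambda[1]=0$ is the class of a Cuntz pair $(\psi',\psi)$, where $\psi'\colon C\to E$ is unital and agrees with $\psi$ modulo $J$.
\item If such a pair has class zero, then $\psi'$ and $\psi$ are approximately unitarily equivalent.
\end{itemize}
In an ultraproduct, approximate unitary equivalence of such maps is unitary equivalence. If $C$ satisfies the UCT and has torsion-free K-theory, then $\mathrm{KL}(C,J)=\Hom(\rK_*C,\rK_*J)$.

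A unitary $w\in E\cap\psi(C)'$ defines a homomorphism $C\otimes\rC(\TT)\to E$. It thus defines a \emph{Bott map} $\beta(w)\colon\rK_*(C)\to\rK_{*+1}(E)$, which is additive in $w$.

\begin{proposition}\label{prop:ultra}
Let $C$ be separable, unital and nuclear, with the UCT and torsion-free K-theory. Let $\psi\colon C\to E$ be unital with $\tau\psi$ faithful.
\begin{enumerate}
\item Every unital $\psi'\colon C\to E$ with $\tau\psi'=\tau\psi$ and $\rK_*(\psi')=\rK_*(\psi)$ is unitarily equivalent to $\psi$.
\item Every homomorphism $k\colon\rK_*(C)\to\rK_{*+1}(E)$ with $\tau k=0$ on $\rK_1(C)$ is a Bott map.
\item If $\beta(w)=0$, then $w$ is a product of two exponentials in $E\cap\psi(C)'$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By Connes' theorem the two maps are unitarily equivalent modulo $J$. Unitaries of $E/J$ lift, so we may assume that they agree modulo $J$. Their Cuntz pair has class zero, because $\rK_*(J)\to\rK_*(E)$ is injective.

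(2) In a copy of $\cZ$ commuting with $\psi(C)$, choose $h=h^*$ such that $e^{ih}$ is a Haar unitary. Then $\psi$ and $e^{ih}$ define a map on $C\otimes\rC(\TT)$ with the faithful product trace. By \eqref{eq:KJ}, $0\oplus k$ is an element of $\mathrm{KL}(C\otimes\rC(\TT),J)$. Change the map by this element, and use (1) to conjugate its restriction to $C$ back to $\psi$.

(3) Choose $h$ as before in a copy of $\cZ$ that also commutes with $w$. The maps on $C\otimes\rC(\TT)$ defined by $e^{ih}$ and $we^{ih}$ have the same trace and K-theory. By (1) there is a unitary $v\in E\cap\psi(C)'$ with $w=e^{ivhv^*}e^{-ih}$.
\end{proof}

\subsection{Selections and open mappings}

We use the one-dimensional case of Michael's theorem, stated in terms of sequences.

\begin{theorem}[{\cite[Theorem 1.2]{Mi}}]\label{thm:michael}
Let $P$ be a Polish space and $P\to X$ a continuous map with non-empty path connected fibres $P_\chi$. Assume the following for all $\xi\in P_\chi$ and all $\chi_n\to\chi$.
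\begin{enumerate}
\item There are $\xi_n\in P_{\chi_n}$ converging to $\xi$.
\item If $\xi_n,\xi_n'\in P_{\chi_n}$ both converge to $\xi$, then they are joined by paths in $P_{\chi_n}$ that converge uniformly to $\xi$.
\end{enumerate}
Then $P\to X$ has a continuous section.
\end{theorem}

\begin{theorem}[\cite{Br}]\label{thm:open}
A continuous homomorphism $\rho$ between Polish groups is open provided that $\overline{\rho(U)}$ is an identity neighbourhood for every identity neighbourhood $U$.
\end{theorem}

\section{K-theory over the solenoid}\label{sec:K}

Let $G$ and $A$ be as in Section \ref{sec:bundle}, and let $\fq$ be the Lie algebra of $G/Z$. The groups $\rK_*(A_\chi)$ are the stalks of a sheaf $\cK=\cK_0\oplus\cK_1$ on $X$. We describe it in terms of the nilpotent operator $\sigma$ on $\rH_*(\fq)$. The relation
\[
 (\theta+1,x)\sim(\theta,e^\sigma x)\qquad\text{on }\RR\times\rH_*(\fq)
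\]
defines a local system on $\RR/\ZZ$. Let $\cV$ be its pullback to $X$. Given $\chi\in X$, choose $\theta_n\in\RR$ with $\chi=\chi_{\theta_n}$ on $\frac1{n!}\ZZ$. Every element of $\cV_\chi$ can be written as $[\theta_n,x_n]$ for each $n$, and $x_n=e^{(\theta_1-\theta_n)\sigma}x_1$. The trace formula below is that of Mathai \cite{Ma}.

\begin{proposition}\label{prop:sheaf}
The sheaf $\cK$ is torsion-free and $\cK\otimes\QQ=\cV$. Under this identification:
\begin{enumerate}
\item the trace is given by $\tau[\theta,x]=\veps(e^{\theta\sigma}x)$;
\item $\cK_\chi$ consists of the elements with $\veps(x_n)\in\ZZ$ for all large $n$;
\item $\cK_1=\cV_1$, and $\cK_0/N\cK_0$ is generated by the class of the unit for every $N\geq1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Gamma$ be a lattice with $\Gamma\cap Z=c\ZZ$ and put $\bar\Gamma=\Gamma/c\ZZ$. Let $G_\RR$ be the real Lie group of $\fg$, with centre $Z_\RR=\RR$, so that $B\bar\Gamma=G_\RR/Z_\RR\Gamma$. The group $Z_\RR\Gamma$ acts on the fibre $\Cs(\Gamma)_{\chi_\theta}$: the lattice acts by left multiplication and $r\in Z_\RR$ acts by $e^{2\pi i\theta r}$. This gives a bundle $\mathcal E_\theta$ of modules over $B\bar\Gamma$. Pairing with it defines maps
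\[
 \mu_\theta\colon\rK_*(B\bar\Gamma)\to\rK_*(\Cs(\Gamma)_{\chi_\theta}),
\]
which are natural in $\Gamma$. For $\theta$ in a compact interval they factor through the algebra of sections over that interval, whose evaluation maps are isomorphisms in K-theory \cite[Section 1]{ELPW}. As $\mu_0$ is the assembly map, all $\mu_\theta$ are bijective.

We have $\mathcal E_{\theta+1/c}=\mathcal E_\theta\otimes\Lambda$, where $\Lambda$ is the line bundle associated with $B\Gamma\to B\bar\Gamma$. Fixing the sign of the extension class accordingly, cap product with $\Lambda$ is rationally $e^{\sigma/c}$. Thus
\begin{equation}\label{eq:monodromy}
 \mu_{\theta+1/c}(x)=\mu_\theta(e^{\sigma/c}x)\qquad\text{for }x\in\rK_*(B\bar\Gamma)\otimes\QQ=\rH_*(\fq).
\end{equation}

Exhaust $G$ by increasing lattices $\Gamma_n$ with $\Gamma_n\cap Z=\frac1{n!}\ZZ$. Continuity of K-theory and \eqref{eq:monodromy} give $\cK\otimes\QQ=\cV$. For $m\geq n$, the maps $\mu_{\theta_m}$ identify the connecting map at $\chi$ with $\rK_*(B\bar\Gamma_n)\to\rK_*(B\bar\Gamma_m)$. By \eqref{eq:K} this kills all torsion for large $m$.

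For rational $\theta$, choose $\Gamma$ with $c\theta\in\ZZ$. Then (1) follows from \eqref{eq:monodromy} and $\tau\mu_0=\veps$. It extends to real $\theta$ by continuity.

An element lies in $\cK_\chi$ exactly if $x_n$ comes from $\rK_*(B\bar\Gamma_n)$ for large $n$. The $x_n$ lie in one finitely generated group, since $\theta_1-\theta_n\in\ZZ$. By \eqref{eq:K}, every finitely generated subgroup of $\rH_+(\fq)$ comes from $\rK_*(B\bar\Gamma_n)$ for large $n$. This proves (2) and $\cK_1=\cV_1$.

Finally, $\veps(x_n)$ is a rational polynomial in $\theta_1-\theta_n$, and $\theta_m-\theta_n\in n!\ZZ$ for $m\geq n$. So $\veps(x_n)$ is eventually constant modulo $N$. By (2), subtracting this constant makes an element of $\rK_0(A_\chi)$ divisible by $N$.
\end{proof}

\begin{lemma}\label{lem:natural}
Let $H$ be a second such group and $\vphi\colon\Cs(G)\to\Cs(H)$ a $\rC(X)$-linear isomorphism. The maps $F$ and $F_0$ induced by $\vphi$ and by its fibre at $0$ satisfy $\pi F=F_0\pi$, $F_0\sigma=\sigma F_0$ and $F\iota=\iota F_0$.
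\end{lemma}

\begin{proof}
The first identity is naturality of assembly. The induced isomorphism of the sheaves $\cV$ is $[\theta,x]\mapsto[\theta,F_0x]$ along the path $\chi_\theta$. It is also locally constant near $0$, and $\chi_{n!}\to0$. Hence $F_0e^{n!\sigma}=e^{n!\sigma}F_0$ for large $n$, and we take logarithms.

For the third identity we describe $\iota$ in terms of the bundle. Let $T_n\subset X$ be the annihilator of $\frac1{n!}\ZZ$. Cutting $X$ along $T_n$ gives a Mayer--Vietoris map $\partial_n\colon\rK_*(A|_{T_n})\to\rK_{*+1}(A)$, which is natural for $\rC(X)$-linear isomorphisms. We have $\rK_*(A_0)=\varinjlim\rK_*(A|_{T_n})$. So it suffices to show that $\iota(x)=n!\,\partial_n(x)$ for large $n$, up to a universal sign.

Represent $x$ by a geometric cycle in $B\bar\Gamma_n$. Its preimage in the circle bundle $B\Gamma_n$ represents $\iota(x)/n!$. We compute the index of this preimage first along the circles. By Fourier transform, the vertical Dirac operator coupled to the Mishchenko bundle is multiplication by $2\pi\theta$ on the $\rC_0$-sections of $(\mathcal E_\theta)_{\theta\in\RR}$. Its index is therefore the product of $\mathcal E$ with the Bott class of a small open arc around $\theta=0$. Pairing this with $x$ gives $\partial_n(x)$.
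\end{proof}

\section{Lifting isomorphisms through the centre}\label{sec:lift}

In this section we prove Theorem \ref{C}. Put $A=\Cs(G)$ and $B=\Cs(H)$. The map $F_0$ is pointed and commutes with $\sigma$. By Proposition \ref{prop:sheaf} it identifies the K-theory sheaves of $A$ and $B$ together with their units and traces, and we write $\cK$ for both. A pointed isomorphism $F$ with $\pi F=F_0\pi$ and $F\iota=\iota F_0$ exists, as one sees by splitting the Gysin sequences. We fix any such $F$.

Let $\cL=\cL_0\oplus\cL_1\subset\cK$ be the image of the K-theory sheaf of $\Cs(\Gamma_1)$. It is a local system of finitely generated free abelian groups, pulled back from the circle, with $\cL\otimes\QQ=\cV$. All its local bases will be homogeneous and contain the class $1$ of the unit.

\subsection{Frames}

For a unital C*-algebra $D$ put $W_1(D)=\mathcal U_\infty(D)$ and $W_0(D)=\mathcal U_\infty(SD)$. Then $\pi_0W_j(D)=\rK_j(D)$ and $\pi_1W_j(D)=\rK_{j+1}(D)$. Block sum makes the fundamental groupoid of $W_j(D)$ a Picard groupoid. It is strictly commutative, since the flip of $u\oplus u$ is implemented by a path of scalar matrices commuting with $u\oplus u$. A \emph{frame} on a graded subgroup $L\subset\rK_*(D)$ is a symmetric monoidal lift of $L$ to these groupoids.

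We only use free groups $L$, and this language serves to avoid choosing a basis. Given a homogeneous basis, a frame amounts to unitaries $u_i$ representing its elements. An isomorphism between two frames amounts to homotopy classes of paths from $u_i$ to $u_i'$. So isomorphisms exist, and they form a torsor under the group of odd homomorphisms $L\to\rK_*(D)$.

A path of unitaries in one fibre of a bundle extends to nearby fibres, and its endpoints can then be moved to nearby unitaries along short geodesics. The germ of the result is unique up to homotopy. We call it the \emph{continuation} of the path. A \emph{continuous frame} on a local system is a family of frames in the fibres, given locally by unitary sections, whose transition isomorphisms are locally obtained by continuation.

\begin{lemma}\label{lem:frames}
Every continuous frame on $\cL_1$ extends to compatible continuous frames on all $\frac1{n!}\cL_1$. The extensions can be prescribed in the fibre at $0$.
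\end{lemma}

\begin{proof}
Consider the step from $\cL'=\frac1{n!}\cL_1$ to $\frac1N\cL'$, where $N=n+1$. Locally, an extension consists of unitaries $v_i$ and paths from $v_i^{\oplus N}$ to $u_i$. These exist because $\cK_1$ is divisible. Extensions have no automorphisms, because $\cK_0$ is torsion-free. So their isomorphism classes form a sheaf, which is a torsor under $\mathcal F=\Hom(\cL',\cK_0/N\cK_0)$. It suffices to show that $\rH^1(X,\{0\};\mathcal F)=0$.

By Proposition \ref{prop:sheaf}(3), $\mathcal F$ is a quotient of $\Hom(\cL',\ZZ/N)$. This finite local system is pulled back from the circle, so it is constant on $X$. Its first cohomology relative to $\{0\}$ thus vanishes. As $\dim X=1$, the same holds for its quotients.
\end{proof}

We now fix frames. The subgroup of $\cL|_{\{0\}}$ annihilated by $\sigma$ has a homogeneous basis $1,\pi(y_1),\dots,\pi(y_r)$ with $y_i\in\rH_+(\fg)$. It spans a constant subsystem of $\cL$, which is locally a direct summand. Represent $1$ by the scalar Bott element. Represent $y_i$ by a unitary $u_i$ over $A$ and $Fy_i$ by a unitary $v_i$ over $B$.

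Extend these choices to continuous frames $s_A$ and $s_B$ on $\cL$. This can be done on each box of a fine cover. The local frames are glued by isomorphisms on the zero-dimensional overlaps, and there are no triple overlaps.

Choose an isomorphism $p_0\colon\vphi_0s_A\to s_B$ in the fibre at $0$ that is constant on $1$. By Lemma \ref{lem:frames}, extend first $s_A$ and then $s_B$ to all $\frac1{n!}\cL_1$, in such a way that $p_0$ extends as well.

\subsection{Marked isomorphisms and their defect}

Let $\cM$ be the set of triples $\xi=(\chi,\psi,p)$ of the following kind. The map $\psi\colon A_\chi\to B_\chi$ is a trace preserving isomorphism that induces the identity of $\cK_\chi$. The \emph{marking} $p\colon\psi s_A\to s_B$ is an isomorphism of frames on $\cL_\chi$ that is constant on $1$. The set $\cM$ contains $\xi_0=(0,\vphi_0,p_0)$, and by classification all its fibres $\cM_\chi$ are non-empty.

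We topologise $\cM$ so that $(\chi_n,\psi_n,p_n)\to(\chi,\psi,p)$ if and only if
\begin{itemize}
\item $\chi_n\to\chi$,
\item $\|\psi_n(a_{\chi_n})-b_{\chi_n}\|\to\|\psi(a_\chi)-b_\chi\|$ for all $a\in A$ and $b\in B$, and
\item $p_n$ is eventually the continuation of $p$.
\end{itemize}

\begin{lemma}\label{lem:polish}
The space $\cM$ is Polish.
\end{lemma}

\begin{proof}
Let $a$ and $b$ run through countable dense $*$-subalgebras over $\QQ(i)$. The numbers $d(a,b)=\|\psi(a_\chi)-b_\chi\|$ embed the space of all trace preserving fibre isomorphisms into $X\times\RR^{\mathbb N}$. They dominate $|\|a_\chi\|-\|b_\chi\||$ and $|\tau(a_\chi)-\tau(b_\chi)|$, and they satisfy the evident estimates for sums, products and adjoints. These inequalities pass to the closure. So a point of the closure comes from an isomorphism exactly if $\inf_bd(a,b)=0$ for all $a$ and $\inf_ad(a,b)=0$ for all $b$. This is a $G_\delta$ condition.

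Inducing the identity of $\cK_\chi$ is an open condition, since it can be tested on a basis of $\cL$. Enlarging the group that acts on markings from $\Hom(\cL/\ZZ1,\cK)$ to $\Hom(\cL/\ZZ1,\cV)$, with odd homomorphisms in both cases, gives a countable covering of this open set. It contains $\cM$ as an open subset.
\end{proof}

Let $\hat\rK_\chi=\varprojlim\rK_0(B_\chi)/n!\rK_0(B_\chi)$, which is compact by Proposition \ref{prop:sheaf}(3). The \emph{defect} of $\xi=(\chi,\psi,p)$ is an element
\[
 \rho(\xi)\in R_\chi=\Hom(\cL_{1,\chi},\RR\times\hat\rK_\chi).
\]

Its real part is given by the determinants $\frac1{2\pi i}\int\tau(\dot uu^*)$ of the paths that make up $p$. Changing the local presentation of the frames adds a continuous function of $\chi$ alone. So the determinants define a continuous map from $\cM$ to an affine bundle over $X$. We take as origin a continuous section of this bundle through the image of $\xi_0$.

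For the profinite part, choose any isomorphism $p'\colon\psi s_A\to s_B$ on $\frac1{n!}\cL_{1,\chi}$. The difference $p-p'$ on $\cL_{1,\chi}$ is well defined modulo $n!$, and these classes are compatible. The class modulo $n!$ vanishes exactly if $p$ extends to $\frac1{n!}\cL_{1,\chi}$. By continuation, this is an open condition on $\xi$.

Given $\chi_n\to\chi$, we identify $\cL_{\chi_n}$ with $\cL_\chi$ for large $n$. For $r_n\in R_{\chi_n}$ we write $r_n\to0$ if the real parts tend to zero and the profinite parts are eventually divisible by each positive integer. By construction,
\begin{equation}\label{eq:defect}
 \rho(\xi_0)=0,\qquad\text{and}\qquad\rho(\xi_n)\to0\ \text{ whenever }\xi_n\to\xi\text{ and }\rho(\xi)=0.
\end{equation}
Changing a marking by an odd homomorphism $k$ changes the defect by $\langle k\rangle=(\tau k,k)|_{\cL_{1,\chi}}$. For $\chi\neq0$ the elements $\langle k\rangle$ are dense in $R_\chi$, since $\tau(N\rK_0(B_\chi))$ is dense in $\RR$ for every $N$.

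\subsection{Marked automorphisms of the simple fibres}

Let $\chi\neq0$. Using $B$ and $s_B$ on both sides, we obtain a Polish group $\cG_\chi$ of marked automorphisms of $B_\chi$. It acts simply transitively on $\cM_\chi$. The defect, now with its natural origin, is a continuous homomorphism $\rho\colon\cG_\chi\to R_\chi$, and $\rho(\gamma\xi)=\rho(\gamma)+\rho(\xi)$.

Let $w\in B_\chi$ be a unitary with $[w]=0$. The usual rotation in $2\times2$ matrices is a natural homotopy from $\Ad w$ to the identity. It defines $\hat w\in\cG_\chi$, and $w\mapsto\hat w$ is a continuous homomorphism. This homotopy has determinant zero and is defined on all unitaries, so $\rho(\hat w)=0$.

If $w$ almost commutes with the unitaries of the frame, then $\Ad w$ also has the \emph{short} marking by short geodesics, which defines $\check w\in\cG_\chi$. The two markings differ by the Bott map $\beta(w)$ on $\cL_\chi$. With the appropriate sign convention,
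\begin{equation}\label{eq:bott}
 \rho(\check w)=\langle\beta(w)\rangle.
\end{equation}

Now let $\chi_n\to\chi$ with all $\chi_n\neq0$. We allow $\chi=0$, and we allow constant sequences. Unitaries $w_n\in B_{\chi_n}$ form a \emph{central sequence} if they asymptotically commute with every $b\in B$. Elements $\gamma_n\in\cG_{\chi_n}$ form a \emph{null sequence} if they asymptotically fix every $b\in B$ and eventually carry the short marking. If $\xi_n\to\xi$ in $\cM$, then $\gamma_n\xi_n\to\xi$ exactly if $(\gamma_n)$ is null.

\begin{lemma}\label{lem:seq}
In this situation the following hold.
\begin{enumerate}
\item Given $(\chi,\psi,p)\in\cM$ and $(\chi_n,\psi_n,p_n)\in\cM$, there are unitaries $w_n$ with $\Ad w_n\circ\psi_n\to\psi$.
\item If $k_n\colon\cL_\chi\to\rK_*(B_{\chi_n})$ are odd homomorphisms with $\langle k_n\rangle\to0$, then there is a central sequence with $\beta(w_n)=k_n$ for large $n$.
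\item If $(w_n)$ is central and $\beta(w_n)=0$ on $\cL_\chi$, then for large $n$ there are paths of unitaries from $1$ to $w_n$ that are uniformly central.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to prove each claim along every free ultrafilter $\omega$, since then any given tolerance fails for only finitely many $n$. The bundle defines a trace preserving embedding of $B_\chi$ into $E=\prod_\omega B_{\chi_n}$.

In (1), $\psi$ and $(\psi_n)$ give two maps $A_\chi\to E$ with the same K-theory and the same faithful trace, so Proposition \ref{prop:ultra}(1) applies. In (2), the map $(k_n)\colon\cL_\chi\to\rK_*(E)$ has values of trace zero. They are divisible by all positive integers, by assumption on $\cL_1$ and by divisibility of $\cK_1$ on $\cL_0$. As $\rK_*(E)$ is torsion-free, the map extends to $\cK_\chi\subset\cL_\chi\otimes\QQ$, and Proposition \ref{prop:ultra}(2) applies. In (3), the Bott map vanishes on all of $\cK_\chi$ by torsion-freeness, and Proposition \ref{prop:ultra}(3) applies.
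\end{proof}

\begin{lemma}\label{lem:rho}
Let $\chi\neq0$.
\begin{enumerate}
\item The homomorphism $\rho\colon\cG_\chi\to R_\chi$ is open and surjective.
\item For $\gamma\in\ker\rho$ there is a continuous path of unitaries $(w_s)_{s\geq0}$ with $w_0=1$ and $\hat w_s\to\gamma$ as $s\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Lemma \ref{lem:seq} for the constant sequence.

(1) Let $U$ be an identity neighbourhood. By Lemma \ref{lem:seq}(2), with homomorphisms vanishing on $\cL_0$, and by \eqref{eq:bott}, the set $\rho(U)$ contains every $\langle k\rangle$ in some neighbourhood of $0$. These elements are dense in that neighbourhood, so $\rho$ is open by Theorem \ref{thm:open}. Its image is an open dense subgroup and hence all of $R_\chi$.

(2) By Lemma \ref{lem:seq}(1), the automorphism underlying $\gamma$ is a limit of inner automorphisms $\Ad w_n$. The Bott map of a unitary sends $1$ to its $\rK_1$-class. So after multiplying by a central sequence from Lemma \ref{lem:seq}(2), we may assume that $[w_n]=0$.

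The marking of $\hat w_n\gamma^{-1}$ differs from the short one by some $k_n$. The element $\hat w_n\gamma^{-1}$ has defect zero, while with the short marking it converges to the identity. Hence $\langle k_n\rangle\to0$. A second multiplication by a central sequence removes $k_n$, so that $\hat w_n\to\gamma$.

Now $(w_{n+1}w_n^*)$ is central and its Bott maps eventually vanish. By Lemma \ref{lem:seq}(3) we can interpolate between consecutive $w_n$, for $n\geq n_0$, while keeping the convergence. Finally, $w_{n_0}$ is connected to $1$ because $B_\chi$ has stable rank one.
\end{proof}

\subsection{The selection}

\begin{proof}[Proof of Theorem \ref{C}]
Put
\[
 P=\{\xi_0\}\cup\{\xi\in\cM_\chi\mid\chi\neq0,\ \rho(\xi)=0\}.
\]
This is a $G_\delta$ subset of $\cM$, hence Polish. By Lemma \ref{lem:rho} its fibres are non-empty and path connected. We check the two conditions of Theorem \ref{thm:michael}. Let $\xi\in P_\chi$ and $\chi_n\to\chi$. Since $P_0$ is a point, we may assume that all $\chi_n\neq0$.

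Lemma \ref{lem:seq}(1) and continuation of the marking give $\xi_n\in\cM_{\chi_n}$ converging to $\xi$. By \eqref{eq:defect}, $\rho(\xi_n)\to0$. Choose identity neighbourhoods $U_n\subset\cG_{\chi_n}$ so small that every sequence $\gamma_n\in U_n$ is null. Each $\rho(U_n)$ is a neighbourhood of $0$. By density we find $k_n$, vanishing on $\cL_0$, and $\gamma_n\in U_n$ with
\[
 \rho(\gamma_n)+\langle k_n\rangle+\rho(\xi_n)=0\qquad\text{and}\qquad\langle k_n\rangle\to0.
\]
Let $(w_n)$ be a central sequence with $\beta(w_n)=k_n$ for large $n$. By \eqref{eq:bott}, the elements $\gamma_n\check w_n\xi_n$ lie in $P$, and they converge to $\xi$. This proves the first condition.

Next let $\xi_n,\xi_n'\in P_{\chi_n}$ both converge to $\xi$. They differ by an element of $\ker\rho$. Lemma \ref{lem:rho}(2) provides unitaries $w_n$ such that $\hat w_n\xi_n$ is joined to $\xi_n'$ by a path in $P_{\chi_n}$ of diameter less than $1/n$. Then $(\hat w_n)$ is null. So $(w_n)$ is central and $\beta(w_n)=0$ for large $n$. By Lemma \ref{lem:seq}(3) there are uniformly central paths $w_n(s)$ from $1$ to $w_n$, along which the Bott maps remain zero. The paths $\hat w_n(s)\xi_n$ lie in $P_{\chi_n}$ and converge uniformly to $\xi$. This proves the second condition.

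We obtain a continuous section $\chi\mapsto(\chi,\psi_\chi,p_\chi)$ of $P$. For $a\in A$, the section $\chi\mapsto\psi_\chi(a_\chi)$ is approximated near every point by elements of $B$, so it belongs to $B$. The same applies to the inverses. Thus the $\psi_\chi$ form a $\rC(X)$-linear isomorphism $\vphi\colon A\to B$. It lifts $\vphi_0$, and it preserves the canonical traces since it does so on every fibre.

It remains to compute $\rK_*(\vphi)$. On each box of a fine cover, the markings provide a path from $\vphi(u_i)$ to $v_i$. On an overlap, two such paths differ by a loop whose class vanishes in every fibre. Since the overlap is zero-dimensional, the loop is null-homotopic. So the paths can be glued, and $\rK_*(\vphi)(y_i)=Fy_i$. By Lemma \ref{lem:natural}, $\rK_*(\vphi)$ also agrees with $F$ on the image of $\iota$. This image, the unit and the $y_i$ span $\rH_*(\fg)$, by exactness of the Gysin sequence. Hence $\vphi$ induces $F$.
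\end{proof}

\section{A family of filiform groups with one C*-algebra}\label{sec:examples}

In this section we prove Theorem \ref{B}. Let $\fg_{0,0}$ have the basis $e_1,\dots,e_8$ and the non-zero brackets
\[
 [e_1,e_i]=e_{i+1}\quad(i\geq2),\qquad[e_2,e_j]=e_{j+2}+e_{j+4}\quad(j\geq3),
\]
where $e_k=0$ for $k>8$. The Jacobi identity holds because $e_1$ and $e_2$ act by commuting operators on the abelian ideal spanned by $e_3,\dots,e_8$. Put $\fq=\fg_{0,0}/\QQ e_8$ and $\fp=\fq/\QQ e_7$.

We write $e^{ij\cdots}$ for products of the dual basis, and normalise the differential by $de^k(x,y)=e^k([x,y])$. The extension $\fg_{0,0}\to\fq$ has the cocycle $\omega=e^{17}+e^{26}+e^{24}$. The form
\[
 \eta=s\,e^{23}+t\,(e^{25}-e^{34})
\]
is closed as well. We define $\fg_{s,t}$ as the central extension of $\fq$ with cocycle $\omega+\eta$. All these Lie algebras are filiform.

\begin{lemma}\label{lem:products}
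We have $\eta\cdot\rH^k(\fq)=0$ for $1\leq k\leq4$.
\end{lemma}

\begin{proof}
By Poincar\'e duality in dimension $7$, it suffices to treat $k=1,2$. Give $e^i$ the weight $i$. The differential is $d_0$ plus a term that lowers weights, where
\[
 d_0e^3=e^{12},\qquad d_0e^4=e^{13},\qquad d_0e^k=e^1e^{k-1}+e^2e^{k-2}\quad(k=5,6,7).
\]
Writing only the indices, $d_0$ acts as follows.
\[
\begin{array}{lll}
24\mapsto123 & 25\mapsto124 & 26\mapsto125\\
35\mapsto125+134 & 27\mapsto126 & 36\mapsto126+135+234\\
45\mapsto135-234 & 37\mapsto127+136+235 & 46\mapsto136+145\\
47\mapsto137+146+245 & 56\mapsto146+236-245 & 57\mapsto147+156+237\\
67\mapsto157+247-256 & & \\[1ex]
235\mapsto1234 & 236\mapsto1235 & 237\mapsto1236\\
246\mapsto1236+1245 & 157\mapsto-1237 & 247\mapsto1237+1246\\
346\mapsto1246+1345 & 167\mapsto1256-1247 & 257\mapsto1247+1256\\
347\mapsto1247+1346+2345 & 356\mapsto1256+1346-2345 & 267\mapsto1257\\
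357\mapsto1257+1347+1356 & 456\mapsto1356-2346 & 1347\mapsto-12345
\end{array}
\]
The table shows three facts for $d_0$. Closed 2-forms have weight at most $8$. All 3-forms of weight at most $9$ are exact. All closed 4-forms of weight at most $15$ are exact. By induction on the highest weight, the corresponding statements on closed forms hold for $d$. Since $\eta$ has weight at most $7$ and $\rH^1(\fq)$ is spanned by $e^1$ and $e^2$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $\lambda\in\rH^5(\fq)$ be the class of $e^{23456}$. Both $\lambda$ and $\eta$ are pulled back from $\fp$. Normalise the integral on $\rH^7(\fq)$ by $\int\omega\lambda=1$. Define an operator $S$ on $\rH^*(\fq)$ by
\[
 Sx=\Bigl(\int x\lambda\Bigr)\eta\quad(x\in\rH^2),\qquad Sy=-\Bigl(\int\eta y\Bigr)\lambda\quad(y\in\rH^5),
\]
and by zero in all other degrees. Its values are pulled back from $\fp$. It vanishes on classes pulled back from $\fp$, because $\dim\fp=6$. In particular $S^2=0$, and $T=1+S$ is invertible. We claim that
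\begin{equation}\label{eq:T}
 T(\omega x)=(\omega+\eta)Tx\qquad\text{for all }x\in\rH^*(\fq).
\end{equation}
As $\eta^2=\eta\lambda=0$, this says $S(\omega x)-\omega Sx=\eta x$. In degree $0$ it reads $S\omega=\eta$. In degree $5$ it follows from $\int\omega\lambda=1$. In the remaining degrees all three terms vanish by Lemma \ref{lem:products}, which includes $\eta\omega=0$.

The transpose $F$ of $T$ is pointed, and satisfies $\pi F=\pi$ and $F\iota=\iota$ for the extension $\fq\to\fp$. Theorem \ref{C}, applied to the identity of $\Cs(\exp\fp)$, gives a trace preserving automorphism of $\Cs(\exp\fq)$ that induces $F$. By \eqref{eq:T}, $F$ intertwines the cap products with $\omega+\eta$ and with $\omega$. A second application of Theorem \ref{C} gives $\Cs(\exp\fg_{s,t})\cong\Cs(\exp\fg_{0,0})$.

The derived algebra of $\fg_{s,t}$ is spanned by $e_3,\dots,e_8$, and its only possibly non-zero bracket is $[e_3,e_4]=-te_8$. So the group is metabelian exactly for $t=0$.

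Finally let $t=0$ and extend scalars to $\CC$. On the derived algebra, $e_1$ acts by a Jordan block $u$ and $e_2$ acts by $f_s(u)=u^2+u^4+su^5$. These operators generate $\CC[u]/(u^6)$. An isomorphism $\fg_{s,0}\otimes\CC\to\fg_{s',0}\otimes\CC$ induces an automorphism of this algebra that maps the span of $u,f_s(u)$ onto the span of $u,f_{s'}(u)$. Hence
\[
 f_s\bigl(au+bf_{s'}(u)\bigr)=cf_{s'}(u)\pmod{u^6}
\]
for some $a\neq0$, $b$ and $c$. The coefficients of $u^2,\dots,u^5$ give in turn $c=a^2$, $b=0$, $a^2=1$ and $s'=as$. So $s'=\pm s$.
\end{proof}

\section{Classification of serial rational groups}\label{sec:class}

In this section we prove Theorem \ref{A}. We first recognise serial rational groups among all discrete groups. The induction is that of \cite[Section 4]{ER}, with a dimension argument for the solenoid in place of the analysis of tori made there.

\begin{lemma}\label{lem:recognise}
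If $G$ is a serial rational group and $\Csr(H)\cong\Cs(G)$, then $H$ is a serial rational group of the same class.
\end{lemma}

\begin{proof}
We use induction on the class, the abelian case being \cite{Sche}. So let $G$ be non-abelian. The algebra $\Cs(G)$ is nuclear and has no non-trivial projections \cite[Section 2]{ER}. Hence $H$ is amenable and torsion-free. By the same reference, the elements of $H$ with finite conjugacy class form an abelian group $N$, and the centre of $\Cs(H)$ is $\rC(\hat N)^H$. The spectrum of this algebra is thus homeomorphic with $X$.

Suppose that $N$ has rank at least $2$. Choose a finitely generated $H$-invariant subgroup $N_0$ of rank at least $2$. Then $H$ acts on the torus $\hat N_0$ through a finite group, so some small disc in $\Hom(N_0,\RR)$ maps injectively to $\hat N_0/H$. Using a linear section of $\Hom(N,\RR)\to\Hom(N_0,\RR)$, we lift this disc to $\hat N$. Its image in the spectrum of $\rC(\hat N)^H$ is an embedded disc, contradicting $\dim X=1$.

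So $N$ has rank one, and $H$ acts on it through $\{\pm1\}$. If the action were non-trivial, the spectrum would be an inverse limit of intervals, contradicting $\rH^1(X;\ZZ)\neq0$. Hence $N$ is the centre of $H$, and $N\cong\rH^1(\hat N;\ZZ)\cong\QQ$.

The fibre $\Cs(H/N)$ has a character. By Lemma \ref{lem:fibres} it must correspond to the fibre $\Cs(G/Z)$. By induction $H/N$ is a serial rational group. A central extension of a rational group by $\QQ$ is again torsion-free, divisible and nilpotent of finite rank, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:linear}
Let $G$ and $H$ be non-abelian rational groups with centre $\QQ$. Every isomorphism $\Cs(G)\to\Cs(H)$ is $\rC(X)$-linear after rescaling the generator of the centre of $H$.
\end{lemma}

\begin{proof}
The isomorphism induces a homeomorphism of $X$. It fixes $0$, which is the only point with a non-simple fibre. So it maps $\chi_\theta$ to $\chi_{h(\theta)}$ for a homeomorphism $h$ of $\RR$ with $h(0)=0$.

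Let $F_0$ be the induced map at $0$. Along the path component of $0$, the induced map of the sheaves $\cV$ is $[\theta,x]\mapsto[h(\theta),F_0x]$. Uniqueness of the trace on the simple fibres and Proposition \ref{prop:sheaf}(1) give
\[
 \veps(e^{\theta\sigma}x)=\veps(e^{h(\theta)\sigma}F_0x).
\]
Choose $x$ such that $F_0x$ has degree $2$ and $\veps(\sigma F_0x)=1$. Then the right-hand side is $h(\theta)$, so $h$ is a polynomial with rational coefficients. By symmetry, so is $h^{-1}$. Therefore $h(\theta)=a\theta$ for some $a\in\QQ^\times$. By density, the homeomorphism is multiplication by $a$ on all of $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $G=\exp\fg$ and suppose that $\Cs(G)\cong\Csr(H)$. By Lemma \ref{lem:recognise}, $H=\exp\fh$ is serial of the same class. Applying Lemma \ref{lem:linear} repeatedly and passing to the fibre at $0$, we obtain isomorphisms $\Cs(\exp\fg_i)\to\Cs(\exp\fh_i)$ for all $i$. They induce pointed maps $F_i$, which commute with $\pi$, $\sigma$ and $\iota$ by Lemma \ref{lem:natural}.

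For $i=1$ the algebra is commutative. Its rational K-theory ring is the exterior algebra on $\fg_1$, and $\fg_1$ is the set of $\rK_1$-classes of its unitaries. So $F_1$ is the exterior power of an isomorphism $\fg_1\to\fh_1$. This shows that $G$ and $H$ are Gysin equivalent.

Conversely, let $(F_i)$ be a Gysin equivalence. Then $F_1$ is induced by a group isomorphism, and hence by a trace preserving isomorphism of C*-algebras. If $F_i$ is induced by such an isomorphism, then so is $F_{i+1}$, by Theorem \ref{C}. At the top of the tower we obtain $\Cs(G)\cong\Cs(H)$.
\end{proof}

\end{document}
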